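\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\e}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Exp}{\operatorname{Exp}}

\begin{document}

\title[Continuity of Lyapunov exponents without domination]{Continuity of Lyapunov exponents without domination for smooth cocycles over expanding maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dominated splittings make Lyapunov exponents stable under perturbation. In their absence, continuity of the exponents over chaotic base systems has been proved under conditions such as fiber bunching, and by Avila, Eskin and Viana for random products of matrices. We show that for smooth cocycles over an expanding map no such condition is needed. In every dimension, all Lyapunov exponents of a $C^\infty$ cocycle of invertible matrices, taken with respect to an equilibrium state, depend continuously on the cocycle, the map and the potential. In particular, the Lyapunov spectrum of the absolutely continuous invariant measure of a $C^\infty$ expanding map varies continuously with the map. The theorem extends to random compositions of expanding maps, and in that form it contains the finitely supported case of the Avila--Eskin--Viana theorem.
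\end{abstract}

\maketitle

\section{Introduction}

Oseledets' theorem \cite{Os} attaches to a linear cocycle a list of growth rates and a measurable family of invariant subspaces. Two continuity questions follow from it: whether the subspaces depend continuously on the base point, and whether the growth rates depend continuously on the cocycle. Domination gives a positive answer to both. This article concerns the second question when there is no domination.

Let $f$ be a continuous map of a compact space $X$ preserving an ergodic probability measure $\mu$, and let $A\colon X\to GL_d(\R)$ be continuous. Write $A^n_x=A(f^{n-1}x)\cdots A(x)$, and let $\sigma_1\geq\dots\geq\sigma_d$ denote singular values. The \emph{Lyapunov exponents} of $A$ are
\[\lambda_i=\lim_{n\to\infty}\frac1n\int\log\sigma_i(A^n_x)\,d\mu(x),\qquad 1\leq i\leq d.\]
When $f$ is invertible, Bochi and Gourmelon \cite{BG} showed that a dominated splitting of index $i$ exists precisely when $\sigma_{i+1}(A_x^n)/\sigma_i(A^n_x)$ tends to zero exponentially and uniformly. Blumenthal and Morris \cite{BM} extended this criterion to injective operators on Banach spaces. Under domination the sum $\lambda_1+\dots+\lambda_i$ is a continuous, even analytic, function of $A$ \cite{Ru}. Conversely, Bochi and Viana \cite{BV} proved that at a $C^0$ continuity point of the exponents the Oseledets splitting is dominated or trivial. (Over expanding maps the $C^0$ picture is less rigid \cite{VY}.)

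It is natural to hope that more regularity will restore continuity. Smoothness does not suffice over every base, as the $C^\infty$ quasiperiodic examples of Wang and You \cite{WY} show. Over chaotic bases, H\"older regularity does not suffice either \cite{BoV,Bu}. Positive results for H\"older cocycles assume \emph{fiber bunching}, which requires the nonconformality of $A$ to be dominated by the hyperbolicity of $f$. Backes, Brown and Butler \cite{BBB} proved continuity for fiber-bunched cocycles with $d=2$. Freijo and Marin \cite{FM} weakened the hypothesis to nonuniform bunching over expanding maps, again for $d=2$. In higher dimensions, continuity at irreducible random products goes back to Furstenberg and Kifer \cite{FK} and Hennion \cite{He}. The reducible case was settled much later.

\begin{thm}[Avila--Eskin--Viana \cite{AEV}]\label{thm:aev}
The Lyapunov exponents of an i.i.d.\ product of finitely many matrices in $GL_d(\R)$, chosen with positive probabilities, depend continuously on the matrices and the probabilities.
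\end{thm}

The result in \cite{AEV} also covers compactly supported distributions. Moduli of continuity in certain cases have since been obtained in \cite{BSTV,LV}. The authors of \cite{AEV} ask for extensions to more general cocycles, and they name the role of fiber bunching as one of the main open questions in the area. We show that for smooth cocycles over expanding maps it can be dispensed with altogether.

Let $M$ be a closed connected manifold. Let $\Exp^\infty(M)$ be the space of $C^\infty$ maps of $M$ which are expanding for some Riemannian metric, with the $C^\infty$ topology. Fix $\alpha\in(0,1]$. For $f\in\Exp^\infty(M)$, each potential $\varphi\in C^\alpha(M)$ has a unique equilibrium state, and we write $\lambda_i(f,\varphi,A)$ for the exponents of $A$ with respect to it.

\begin{thm}\label{thm:main}
For every $d\geq1$ and $1\leq i\leq d$, the function $\lambda_i$ is continuous on
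\[\Exp^\infty(M)\times C^\alpha(M)\times C^\infty(M,GL_d(\R)).\]
\end{thm}

No domination, bunching, irreducibility or simplicity is assumed. Thus a gap $\lambda_i>\lambda_{i+1}$ persists under smooth perturbation whether or not it comes from a dominated splitting. For fixed $f$ and $\varphi$ the Oseledets subspaces over the natural extension then vary continuously in measure, by a theorem of Backes and Poletti \cite{BP}. The derivative cocycle gives the following.

\begin{cor}\label{cor:derivative}
The Lyapunov exponents of a $C^\infty$ expanding map with respect to its absolutely continuous invariant probability measure depend continuously on the map in the $C^\infty$ topology.
\end{cor}

We prove a version of Theorem \ref{thm:main} for random maps. Fix a finite alphabet $\Ac$ and a Riemannian metric on $M$; we now allow $M$ to be a point. A \emph{system} is a family $(f_a,\varphi_a,A_a)_{a\in\Ac}$, where $f_a\colon M\to M$ is $C^\infty$ and expanding for this metric, $\varphi_a\in C^\alpha(M)$, and $A_a\in C^\infty(M,GL_d(\R))$. On $X=\Ac^\N\times M$ we define
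\[f(\omega,\xi)=\big((\omega_{n+1})_n,f_{\omega_0}(\xi)\big),\qquad \varphi(\omega,\xi)=\varphi_{\omega_0}(\xi),\qquad A(\omega,\xi)=A_{\omega_0}(\xi),\]
and we let $\mu$ be the equilibrium state of $\varphi$.

\begin{thm}\label{thm:random}
All Lyapunov exponents of $A$ with respect to $\mu$ depend continuously on the system.
\end{thm}

A one-letter alphabet gives Theorem \ref{thm:main}. When $M$ is a point and $e^{\varphi_a}$ is a probability vector we recover Theorem \ref{thm:aev}, which is not used in the proof. Our argument gives no modulus of continuity, and it does not cover Anosov diffeomorphisms.

The obstruction to continuity, identified in \cite{FK}, is an invariant subbundle $W$ of the limit cocycle on which growth is slower than the top rate. Following \cite{AEV} we call it the \emph{equator}. As in \cite{AEV} we use an induction over dimensions inside the equator, but we construct no Margulis functions. After perturbation, an $m$-dimensional subspace can remain near $W$ for some maximal time $T_m$. We show by descending induction on $m$ that vectors away from $W$ grow at the full rate for times of order $T_m$.

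The holonomies which bunching would provide are replaced by an inequality of Lasota--Yorke type \cite{LY}. As in Yomdin's theory \cite{Yo}, high smoothness lets the contraction of inverse branches outweigh any fixed exponential rate. We use this twice: to prove that long-lived subspaces are close to smooth fields, and to replace such a field when a rare event destroys it.

Basic estimates are collected in \S\ref{sec:prelim}. In \S\ref{sec:slow} we prove the smoothing result and construct the equator. Theorem \ref{thm:random} is proved in \S\ref{sec:hard}, and Corollary \ref{cor:derivative} in \S\ref{sec:derivative}.

\section{Preliminaries on expanding maps}\label{sec:prelim}

In \S\S\ref{sec:prelim}--\ref{sec:hard} we fix a sequence of systems, indexed by $k$, converging to a limit system. The index is usually omitted, so that $f,\mu,A$ refer to the $k$th system unless the limit is mentioned. The symbol $o(1)$ refers to $k\to\infty$. Constants $C$ do not depend on $k$ and may change from line to line. Estimates are uniform in the points, vectors and subspaces involved. For example, ``$Y\geq-o(n)$ with probability $1-o(1)$'' means that $\Pb(Y<-\zeta n)\leq\zeta$ for a sequence $\zeta=\zeta_k\to0$ independent of these data.

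By passing to exterior powers it suffices to prove continuity of $\lambda_d$. We multiply all the cocycles by one constant so that $\lambda_d=0$ for the limit system. Put $\Phi^n_y=(A^n_y)^{-1}$. Then
\[-\lambda_d=\inf_n\frac1n\int\log\|\Phi^n_y\|\,d\mu(y).\]
The measures $\mu$ converge weakly (see below), so $-\lambda_d$ is upper semicontinuous. What must be shown is that
\begin{equation}\label{eq:goal}
-\lambda_d\geq-o(1).
\end{equation}
For this we may pass to subsequences freely. Fix $\theta<1$ and $b\geq1$ such that $\|(Df_a)^{-1}\|\leq\theta$ and $\|A^{\pm1}\|\leq e^b$ for all large $k$.

We identify subspaces of $\R^d$ with their orthogonal projections, and write $|U-U'|$ for the operator norm distance. For subspaces of equal dimension this is the largest distance from a unit vector of $U$ to $U'$, and
\[|GU-GU'|\leq\|G\|\|G^{-1}\||U-U'|\qquad\text{for }G\in GL_d(\R).\]
A \emph{field} is a measurable map from $X$, or a subset of $X$, to a Grassmannian.

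\subsection{Backward paths}

Distances in $X$ are measured in the $M$-coordinate only. Thus a ball $B(x,s)$ is the product of $\Ac^\N$ with a ball of $M$. A map on a ball of $X$, or on $X$, is \emph{smooth} if it is a smooth function of the $M$-coordinate alone.

Fix $\varrho>0$ so small that balls of radius $4\varrho$ in $M$ are convex and each $f_a$ is injective on them. The inverse branch $g$ of $f^n$ taking $f^ny$ to $y$ is defined on $B(f^ny,4\varrho)$ and contracts distances by $\theta^n$. We set
\[B_n(y,s)=g\big(B(f^ny,s)\big),\qquad B_n(y)=B_n(y,\varrho).\]
For $s\leq2\varrho$ the set $B_n(y,s)$ consists of the points which have the same first $n$ symbols as $y$ and whose orbits stay within $s$ of that of $y$ up to time $n$.

Let $\psi$ be the normalized potential associated with $\varphi$ by the Ruelle--Perron--Frobenius theorem \cite{PU}. The weights
\[\Pb_x(y)=\exp\sum_{i<n}\psi(f^iy),\qquad y\in f^{-n}x,\]
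sum to one and define a Markov chain $x_0=x,x_1,x_2,\dots$ with $f(x_{i+1})=x_i$. We call its trajectories \emph{backward paths}, and write $\Pb_x,\E_x$ for its law and expectation. For a vector $v$ or a subspace $U$ at $x$ we put
\[v_n=\Phi^n_{x_n}v,\qquad U_n=\Phi^n_{x_n}U.\]
The eigenfunctions of the transfer operators are uniformly H\"older and bounded above and below. By uniqueness they converge as $k\to\infty$, so the potentials $\psi$ converge uniformly with bounded H\"older constants. We use the following standard facts.
\begin{enumerate}
\item[(P1)] For each inverse branch $g$ we have $\mu(gS)=\int_S\Pb_x(gx)\,d\mu(x)$. In particular $\mu$ is stationary for the chain.
\item[(P2)] If $g$ is continued from $x$ to $x'$ along a curve of bounded length, then $\Pb_x(gx)\leq C\Pb_{x'}(gx')$.
\item[(P3)] Balls of radius $s$ have measure at least $c(s)>0$, independently of $k$.
\item[(P4)] For the limit system and continuous $u$, we have $\E_xu(x_n)\to\int u\,d\mu$ uniformly in $x$. For fixed $n$, the functions $x\mapsto\E_xu(x_n)$ converge uniformly as $k\to\infty$. Hence the measures $\mu$ converge weakly.
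\end{enumerate}
The set $B_n(y,2\varrho)$ contains at most one point of $f^{-n}x$. So (P1)--(P3) give
\begin{equation}\label{eq:bowen}
\Pb_x\big(x_n\in B_n(y,2\varrho)\big)\leq C\mu(B_n(y))\quad\text{for all }x,
\end{equation}
and the same bound holds for $\mu(B_n(y,2\varrho))$. They also show that the relative measure of a set $Z$ in $B_n(y)$ is comparable to $\mu\{x\in B(f^ny,\varrho):gx\in Z\}$.

Given $Z\subset X$ and $\eta>0$, call a pair $(y,n)$ \emph{heavy} if $\mu(Z\cap B_n(y))>\eta\mu(B_n(y))$. The following is a form of Vitali's covering lemma.

\begin{lem}\label{lem:cover}
For each $Q$ there is a finite set $\Dc$ of pairs such that
\[\sum_{(y,n)\in\Dc}\mu(B_n(y))\leq\mu(Z)/\eta,\]
and such that for every heavy pair $(y',n')$ with $n'\leq Q$ there is $(y,n)\in\Dc$ with $n\leq n'$ and $y'\in B_n(y,2\varrho)$.
\end{lem}

\begin{proof}
For $n=0,1,\dots,Q$ in turn, add heavy pairs $(y,n)$ to $\Dc$ for as long as the sets $B_n(y)$ can be kept disjoint. Disjointness gives finiteness and the bound on the sum. If $(y',n')$ is heavy, then $B_{n'}(y')$ meets some selected $B_n(y)$ with $n\leq n'$. Hence $y'\in B_n(y,2\varrho)$.
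\end{proof}

\subsection{A Lasota--Yorke inequality}

For a smooth map $u$ on a ball put $\|u\|_r=\sum_{i\leq r}\sup|\nabla^iu|$. The inverse branches $g$ of $f^n$ are compositions of contractions, so their derivatives of each order are bounded independently of $n$. By the Leibniz rule,
\begin{equation}\label{eq:crude}
\|x\mapsto\Phi^n_{gx}\|_r\leq C_r(n+1)^re^{bn}.
\end{equation}

Let $u$ be a smooth map on $B(y,\varrho)$, with values in either a Grassmannian or an exterior power of $(\R^d)^*$. Its push-forward is the smooth map
\[\Gamma u(x)=A(gx)\cdot u(gx),\qquad x\in B(fy,\varrho),\]
where $g(fy)=y$ and the dot is the natural action. Iterates $\Gamma^n$ are taken along the orbit of $y$.

\begin{lem}\label{lem:LY}
For every $R>0$ the following hold for all sufficiently large $r$.
\begin{enumerate}
\item[(a)] If $u$ takes values in an exterior power, then $\|\Gamma u\|_r\leq e^{-R}\|u\|_r+C_{R,r}\|u\|_0$.
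\item[(b)] For each $h>0$ there are $t>0$ and $C$ with this property. If $U,U'$ are smooth fields on $B(y,\varrho)$ with $\|U\|_r,\|U'\|_r\leq h$, and $Y$ is $t$-dense in this ball, then
\[\|\Gamma U-\Gamma U'\|_r\leq e^{-R}\|U-U'\|_r+C\sup_Y|U-U'|.\]
\end{enumerate}
\end{lem}

\begin{proof}
By the chain rule, $\nabla^r(\Gamma u)$ is a sum of two terms. The first is the image of $(\nabla^ru\circ g)(Dg)^{\otimes r}$ under a linear map whose norm is at most some $C_1=C_1(b,d)$. The second involves only derivatives of $u$ of order less than $r$. In case (b), both the linear map and the second term are smooth functions of the $(r-1)$-jet, hence Lipschitz on bounded sets. Therefore
\[\|\Gamma U-\Gamma U'\|_r\leq C_1\theta^r\|U-U'\|_r+C_{r,h}\|U-U'\|_{r-1},\]
and likewise in case (a). Take $r$ so large that $C_1\theta^r\leq e^{-R}/3$. The interpolation inequality $\|u\|_{r-1}\leq\e\|u\|_r+C_{r,\e}\|u\|_0$ with small $\e$ gives (a). For (b), use also $\|u\|_0\leq\sup_Y|u|+t\|u\|_r$ with small $t$.
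\end{proof}

\section{Slow fields and the equator}\label{sec:slow}

Fix a number $\chi<0$; its value is specified in Proposition \ref{prop:equator}. Let $L=L_k\to\infty$ and let $\beta\geq0$ be a constant.

\begin{defn}\label{def:slow}
A field $U$ of $m$-planes on $X$, depending on $k$, is \emph{$(\beta,L)$-slow} if there are sets $\Omega$ with $\mu(\Omega)\geq1-\beta-o(1)$ and numbers $\zeta=o(1)$ such that:
\begin{enumerate}
\item[(i)] if $y\in\Omega$, then $\|\Phi^L_y\|\leq e^{\zeta L}$ and $\|\Phi^L_y|_{U(f^Ly)}\|\leq e^{(\chi+\zeta)L}$;
\item[(ii)] $\Pb_x(x_L\in\Omega,\ |v_L|<e^{-\zeta L})\leq\zeta$ for every $x$ and every unit vector $v\perp U(x)$.
\end{enumerate}
\end{defn}

We write $U^{(i)}(y)=\Phi^i_yU(f^iy)$ for the field obtained by transporting $U$ through $i$ steps of the chain.

\begin{lem}\label{lem:unique}
If $U$ and $U'$ are $(\beta,L)$-slow fields of $m$-planes, then $|U-U'|\leq e^{\chi L/2}$ outside a set of measure $2\beta+o(1)$.
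\end{lem}

\begin{proof}
Suppose that a unit vector $u\in U'(x)$ has a component $v$ orthogonal to $U(x)$ with $|v|>e^{\chi L/2}$. If $x_L\in\Omega\cap\Omega'$, then (i) gives $|v_L|\leq e^{\chi L+o(L)}$, which is less than $e^{-\zeta L}|v|$. So $\Pb_x(x_L\in\Omega\cap\Omega')\leq\zeta$ by (ii). Integrating over such $x$ proves the lemma.
\end{proof}

\subsection{Slow fields are nearly smooth}

\begin{prop}\label{prop:smooth}
For every $r\geq1$ there are $C_r,\beta_r>0$ with the following property. Let $\beta\leq\beta_r$, and suppose that $U^{(i)}$ is $(\beta,L)$-slow for $0\leq i\leq L$. Then for large $k$ there is a smooth field $V$ on $X$ with $\|V\|_r\leq C_r$ such that $|U-V|\leq e^{\chi L/4}$ outside a set of measure $C_r\beta+o(1)$.
\end{prop}

\begin{proof}
We may assume that $0<m<d$ and that $r$ is large. Put
\[\kappa=\min\{1/2,\ |\chi|/(16b)\},\qquad l=\lfloor\kappa L\rfloor,\]
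so that $e^{2bl}\leq e^{|\chi|L/8}$.

\medskip
\noindent\emph{Step 1: a smooth form whose kernel approximates $U^{(l)}$.}
Fix $x^*\in X$. Choose independently $d-m$ inverse branches $g_i$ of $f^L$ on $B(x^*,2\varrho)$ with law $\Pb_{x^*}$, and $d-m$ uniformly distributed unit vectors $e_i$. Define
\[\xi_i(x)=\langle e_i,\Phi^L_{g_ix}\,\cdot\,\rangle,\qquad\Xi=\xi_1\wedge\dots\wedge\xi_{d-m}.\]
By \eqref{eq:crude} we have $\|\Xi\|_r\leq e^{dbL+o(L)}$.

Fix $x\in B(x^*,2\varrho)$, and let $\Omega$ be the set associated with $U^{(l)}$. Given $\xi_1,\dots,\xi_{i-1}$, choose a unit vector $u_i\perp U^{(l)}(x)$ annihilated by them at $x$. By (P2) and (ii), outside an event of probability $C\Pb_x(x_L\notin\Omega)+o(1)$ we have
\[g_ix\in\Omega\quad\text{and}\quad|\xi_i(x)u_i|\geq e^{-\zeta L}/L\qquad\text{for all }i.\]
The matrix $(\xi_i(x)u_j)$ is triangular, so then $|\Xi(x)|\geq e^{-o(L)}$. By (i), each $\xi_i(x)$ has norm at most $e^{o(L)}$, and norm at most $e^{\chi L+o(L)}$ on $U^{(l)}(x)$. Hence the linear map $(\xi_i(x))_i\colon\R^d\to\R^{d-m}$ has least singular value at least $e^{-o(L)}$, and
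\begin{equation}\label{eq:form}
|\Xi(x)|\geq e^{-o(L)},\qquad|\ker\Xi(x)-U^{(l)}(x)|\leq e^{\chi L/2}.
\end{equation}
By Fubini's theorem we can fix the $g_i$ and $e_i$ so that \eqref{eq:form} holds on $B(x^*,2\varrho)$ outside a set $Z$ of measure $C\beta+o(1)$.

\medskip
\noindent\emph{Step 2: a bound on the derivatives.}
Apply Lemma \ref{lem:cover} to $Z$, with $\eta$ a large constant multiple of $\mu(Z)+1/k$. If $\beta$ is small, we obtain $y\in B(x^*,\varrho)\setminus Z$ such that no pair $(y,n)$ with $n\leq l$ is heavy. Let $\Xi_n=\Gamma^n\Xi$ on $B(f^ny,\varrho)$. Since $A$ is invertible,
\[|\Xi_l(f^ly)|\geq e^{-dbl-o(L)}.\]
Use Lemma \ref{lem:LY}(a) with $R=db+1+2db/\kappa$, and let $c=e^{-R}/C_{R,r}$. If $\|\Xi_n\|_0\leq c\|\Xi_n\|_r$ for all $n<l$, then
\[\|\Xi_l\|_r\leq(2e^{-R})^l\|\Xi\|_r\leq e^{-dbl-dbL+o(L)},\]
which is a contradiction.

Thus $\|\Xi_n\|_0>c\|\Xi_n\|_r$ for some $n<l$. It follows that $|\Xi_n|\geq\frac c2\|\Xi_n\|_r$ on a ball $B_*\subset B(f^ny,\varrho)$ whose radius depends only on $r$. On $B_*$ the field $V_*=\ker\Xi_n$ is smooth, with $\|V_*\|_r\leq C_r$. Since $(y,n)$ is not heavy, \eqref{eq:form} gives
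\[|V_*-U^{(l-n)}|\leq e^{2bl}e^{\chi L/2}\leq e^{3\chi L/8}\]
on $B_*$ outside a set of measure $C\beta+o(1)$.

\medskip
\noindent\emph{Step 3: a global field.}
Choose $n_0=n_0(r)$ such that every ball of radius $\varrho$ is mapped into $B_*$ by some inverse branch of $f^{n_0}$. By Lemma \ref{lem:unique}, in the last estimate we may replace $U^{(l-n)}$ by $U^{(n_0)}$ at the cost of a factor $2$. Pushing $V_*$ forward $n_0$ times, we obtain on each ball of radius $\varrho$ a smooth field of $C^r$ norm at most $C_r$. It lies within $C_re^{3\chi L/8}$ of $U$ outside a set of measure $C_r\beta+o(1)$.

Take finitely many such balls whose concentric balls of radius $\varrho/2$ cover $X$. If $\beta$ is small, then (P3) and equicontinuity show that the local fields are uniformly close on the overlaps of the smaller balls. Average them with a fixed smooth partition of unity, and apply the nearest-point retraction onto the Grassmannian. This gives $V$.
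\end{proof}

\begin{cor}\label{cor:limit}
Suppose that $U^{(i)}$ is $(0,L)$-slow for $0\leq i\leq L$. Then along a subsequence there is a $C^\infty$ field $U_\infty$, invariant under the limit cocycle, such that $|U-U_\infty|=o(1)$ outside a set of measure $o(1)$.
\end{cor}

\begin{proof}
By (P3) and equicontinuity, the fields given by Proposition \ref{prop:smooth} for two values of $r$ differ by $o(1)$ uniformly. So along a subsequence they all have the same uniform limit $U_\infty$, which is $C^\infty$. By Lemma \ref{lem:unique}, $|U^{(1)}-U|=o(1)$ outside a set of measure $o(1)$. The continuous function $y\mapsto|A(y)U_\infty(y)-U_\infty(fy)|$ is therefore $o(1)$ outside a set of measure $o(1)$. The limit measure has full support, so for the limit system this function vanishes.
\end{proof}

\subsection{The equator}

Apart from smoothness, the next result belongs to the theory of nonrandom filtrations \cite{FK,Ki}.

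\begin{prop}\label{prop:equator}
For the limit system there are $\chi<0$ and a smooth invariant field $W$ of proper subspaces, possibly zero, such that as $n\to\infty$:
\begin{enumerate}
\item[(a)] $\displaystyle\frac1n\int\Big[(\log\|\Phi^n_y\|)^++\big(\log\|\Phi^n_y|_{W(f^ny)}\|-\chi n\big)^+\Big]\,d\mu(y)\to0$;
\item[(b)] $\displaystyle\frac1n\E_x\log\frac{\dist(v_n,W(x_n))}{\dist(v,W(x))}\to0$, uniformly in $x$ and $v\notin W(x)$.
\end{enumerate}
\end{prop}

\begin{proof}
Apply Oseledets' theorem to the stationary chain, whose top exponent is $0$. Let $\chi$ be the next exponent, or $-1$ if there is none. For almost every path there is a proper subspace $E$, consisting of the exponentially decaying vectors, such that for all $v$
\begin{equation}\label{eq:osel}
\|\Phi^n_{x_n}\|\leq e^{o(n)},\qquad\|\Phi^n_{x_n}|_E\|\leq e^{\chi n+o(n)},\qquad\dist(v_n,E_n)\geq e^{-o(n)}\dist(v,E).
\end{equation}

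Let $m$ be the largest integer for which
\[\pi(x)=\sup_{\dim U=m}\Pb_x(U\subset E)\]
is positive on a set of positive measure. The supremum is attained, by upper semicontinuity. We have $\pi(x)\leq\E_x\pi(x_1)$, so $\pi$ is almost everywhere constant by ergodicity. By L\'evy's zero--one law, the conditional probability of $\{U\subset E\}$ given $x_0,\dots,x_n$ tends to $1$ on this event. That conditional probability is at most $\pi(x_n)$, so $\pi=1$.

Thus for almost every $x$ there is an $m$-plane $W(x)$ contained in $E$ almost surely. Maximality of $m$ gives $\Pb_x(v\in E)=0$ for each $v\notin W(x)$. Hence $W$ is unique and invariant, and (a) follows from \eqref{eq:osel}.

By compactness, $\Pb_x(\dist(v,E)\leq s)\to0$ as $s\to0$, uniformly over unit vectors $v\perp W(x)$. Together with \eqref{eq:osel}, this shows that $W=W^{(i)}$ is $(0,L)$-slow for the constant sequence of systems and any $L\to\infty$. By Corollary \ref{cor:limit}, $W$ agrees almost everywhere with a smooth invariant field, which we also call $W$.

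For (b), consider the induced Feller chain on the projectivization of the bundle $\R^d/W$. The expression in (b) is the expected time average of a continuous function on this compact space. Every stationary measure projects to $\mu$, by (P4). For almost every $x$ and each $v\notin W(x)$, the estimates \eqref{eq:osel} give $\frac1n\log\dist(v_n,W(x_n))\to0$ almost surely. So the function has integral zero against every stationary measure. The Krylov--Bogolyubov argument now gives uniform convergence.
\end{proof}

From now on $W$ and $\chi$ are fixed. For $v\neq0$ at $x$ put
\[\angle v=\dist(v,W(x))/|v|.\]
A subspace \emph{lies in the $\e$-cone} if all its nonzero vectors satisfy $\angle v\leq\e$. If $U$ lies in the $\e$-cone and $\angle v\geq2\e$, then comparing $v$ with its orthogonal projection to $U$ gives
\begin{equation}\label{eq:angle}
\dist(v,U)\geq\e|v|.
\end{equation}

We return to the $k$th system. Time spent near $W$ costs growth, in the following sense.

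\begin{lem}\label{lem:upper}
Let $\e'=o(1)$. There are random variables $\mathcal R_n\geq0$ such that, for all unit vectors $v$ at once,
\[\log|v_n|\leq\chi\cdot\#\{0\leq i<n:\angle v_i\leq\e'\}+\mathcal R_n.\]
They satisfy $\sup_x\E_x\mathcal R_n\leq\eta n+C_\eta$ for every $\eta>0$, all $n$, and all $k\geq k_\eta$.
\end{lem}

\begin{proof}
Let $\mathcal R_n$ be the least nonnegative function for which the inequality holds. Fix $s$, and let $u$ be $1$ plus the integrand of Proposition \ref{prop:equator}(a) with $n=s$, computed for the $k$th system. For large $k$,
\[\log(|v_{i+s}|/|v_i|)\leq u(x_{i+s})+\chi s\cdot\mathbf 1\{\angle v_i\leq\e'\}.\]
Sum over $i<n$ and divide by $s$. This gives $\mathcal R_n\leq s^{-1}\sum_{i<n}u(x_{i+s})+Cs$. If $s$ is large, Proposition \ref{prop:equator}(a) and (P4) give $\sup_x\E_xu(x_i)\leq\eta s$ for all large $i$ and $k$.
\end{proof}

\section{Proof of Theorem \ref{thm:random}}\label{sec:hard}

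Choose $t_k\to\infty$ so slowly that, for $n\leq t_k^2$ and all $x$ and unit $v$, the values of $\E_x\log|v_n|$ for the $k$th system and for the limit differ by at most $1$. Put $\e=1/t_k$.

We say that a sequence of times $T=T_k\geq t_k$ has \emph{full growth} if, for every fixed integer $K\geq1$,
\[\E_x\log|v_{KT}|\geq-o(T)\qquad\text{for all $x$ and all unit $v$ with }\angle v\geq\e.\]
By Lemma \ref{lem:upper}, the same lower bound then holds at all times $n\leq KT$. By Proposition \ref{prop:equator}(b), the sequence $t_k$ has full growth.

Choose $S=S_k\geq t_k$ so large that $S^{-1}\int\log\|\Phi^S_y\|\,d\mu\leq-\lambda_d+1/k$. If $S$ has full growth, then \eqref{eq:goal} follows.

For $0\leq m\leq d$ define
\[q_m(n)=\sup_x\sup_{\dim U=m}\Pb_x(U_i\text{ lies in the $\e$-cone for }0\leq i\leq n).\]
The Markov property gives $q_m(n+n')\leq q_m(n)q_m(n')$. Let $T_m$ be the least $n\geq t_k$ such that $q_m(n)\leq\frac12$ or $n=S$. Then
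\[t_k=T_d\leq T_{d-1}\leq\dots\leq T_0=S.\]
It therefore suffices to prove the following.

\begin{prop}\label{prop:induction}
If $T_{m+1}$ has full growth, then so does $T_m$ along a subsequence.
\end{prop}

Write $T'=T_{m+1}$ and $T=T_m$. If $T/T'$ is bounded along a subsequence there is nothing to prove. So assume that $T/T'\to\infty$. Then $q_{m+1}(T')\leq\frac12$ and $q_m(T-1)>\frac12$, and submultiplicativity gives
\begin{equation}\label{eq:hazard}
1-q_m(n)\leq Cn/T\qquad\text{for all }n\geq1.
\end{equation}
The proof has four parts.
\begin{itemize}
\item In \S\ref{ss:quotient} we show that while an $m$-plane stays near $W$, all vectors grow at the full rate modulo that plane.
\item In \S\ref{ss:traps} we find such planes at most points of $X$, and show that they form slow fields.
\item Over a time $\delta T$ these planes are lost with probability of order $\delta$. In \S\ref{ss:cut} we construct a replacement on the part of the path after the loss.
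\item In \S\ref{ss:end} we deduce that a loss is rarely harmful, because the vector is usually far from $W$ when the replacement begins.
\end{itemize}

\subsection{Growth modulo a trapped plane}\label{ss:quotient}

\begin{lem}\label{lem:quotient}
There is a sequence $n_*$ with $T'=o(n_*)$ and $n_*=o(T)$ which has the following property. Let $\e\leq\e'=o(1)$ and $N/n_*\to\infty$. Let $U$ be an $m$-plane at $x$ and let $v\notin U$. Then with probability $1-o(1)$, either $U_i$ fails to lie in the $\e'$-cone for some $i\leq N$, or
\[\dist(v_N,U_N)\geq e^{-o(N)}\dist(v,U).\]
\end{lem}

\begin{proof}
Let $U^+$ be any $(m+1)$-plane, fix $K$, and put $n=K^2T'$. With probability at least $1-2^{-K}$, the plane $U_i^+$ contains a vector with $\angle>\e$ at some time $i\leq KT'$. Applying full growth of $T'$ from the first such time gives
\[\frac1n\E_x\log\|\Phi^n_{x_n}|_{U^+}\|\geq-b/K-2^{-K}b-o(1).\]
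Let $K\to\infty$ sufficiently slowly with $k$, and let $n_*=K^2T'$. In view of Lemma \ref{lem:upper}, with probability $1-o(1)$ there is then a unit vector $u\in U^+$ with $|u_{n_*}|\geq e^{-o(n_*)}$.

Take $U^+=U\oplus\R v$. By Lemma \ref{lem:upper}, with probability $1-o(1)$ we have $\angle u_i>2\e'$ for all but $o(n_*)$ times $i<n_*$. Choose such a time with $i\geq n_*-o(n_*)$. If $U_i$ lies in the $\e'$-cone, then \eqref{eq:angle} gives
\[\dist(u_i,U_i)\geq\e'|u_i|\geq e^{-o(n_*)}.\]
Since $U^+/U$ is one-dimensional, this proves the assertion with $n_*$ in place of $N$.

Now divide $[0,N]$ into blocks of length $n_*$. By the Markov property, the expected proportion of blocks on which the assertion fails is $o(1)$. On any block, the distance from $v_i$ to $U_i$ shrinks by a factor of at most $e^{bn_*}$. The lemma follows from Markov's inequality.
\end{proof}

\subsection{Trapped planes at typical points}\label{ss:traps}

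\begin{lem}\label{lem:traps}
For each sequence $H\geq t_k$ there is a field $U$ of $m$-planes such that, when $x_0$ has law $\mu$, the orbit of $U(x_0)$ stays in the $2\e$-cone for $H$ steps with probability at least $1-CH/T$.
\end{lem}

\begin{proof}
Let $j=C_1H$, where $C_1$ is a large integer. By \eqref{eq:hazard} there is an $m$-plane $U^*$ at some point $x^*$ which stays in the $\e$-cone for $j+H$ steps with probability at least $1-CH/T$.

For $x\in X$, choose measurably a shortest curve from $f^jx$ to $x^*$. Continue along it the inverse branch taking $f^jx$ to $x$, and let $y(x)\in f^{-j}x^*$ be the endpoint. The distance from $x$ to $y(x)$ is at most $C\theta^j$. By (P1) and (P2),
\[\mu\{x:y(x)=y\}\leq C\Pb_{x^*}(y).\]
Set $U(x)=\Phi^j_{y(x)}U^*$. Paths from $x$ and from $y(x)$ which follow the same branch have comparable probabilities and stay within $C\theta^j$ of each other. For $H$ steps the corresponding images of $U(x)$ differ by at most $\theta^je^{CH}\leq e^{-H}$, if $C_1$ is large. Since $W$ is Lipschitz and $e^{-H}=o(\e)$, the lemma follows.
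\end{proof}

Suppose that $L/n_*\to\infty$, $i+L\leq H$, and $CH/T\leq\beta+o(1)$. Then $U^{(i)}$ is $(\beta,L)$-slow. To see this, let $\Omega$ be the set of endpoints of those paths of length $L$ along which $U^{(i)}$ stays in the $2\e$-cone and $\mathcal R_L\leq\zeta L$, where $\zeta\to0$ slowly. Condition (i) of Definition \ref{def:slow} follows from Lemma \ref{lem:upper}, and condition (ii) from Lemma \ref{lem:quotient}.

Fix $L_0$ with $n_*=o(L_0)$ and $L_0=o(T)$, and apply Corollary \ref{cor:limit} to the field obtained with $H=2L_0$. After passing to a subsequence, we obtain a smooth field of $m$-planes $U_\infty\subset W$, invariant under the limit cocycle. By Lemma \ref{lem:unique},
\begin{equation}\label{eq:close}
\begin{gathered}
\text{every $(\beta,L_0)$-slow field of $m$-planes is within $o(1)$ of $U_\infty$}\\
\text{outside a set of measure }2\beta+o(1).
\end{gathered}
\end{equation}

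\subsection{Replacing a lost plane}\label{ss:cut}

The next result is the main step. Its hypothesis concerns only the endpoint of a path, and its conclusion holds whatever the starting point.

\begin{prop}\label{prop:cut}
For each integer $D\geq2$ there are $C_D,\delta_D>0$ with the following property. Let $0<\delta<\delta_D$ and $N=\lfloor\delta T\rfloor$. For large $k$ there exist a field $V$ of $m$-planes, a number $\e'$ with $\e\leq\e'=o(1)$, and a finite set $\Dc$ of pairs with
\[\sum_{(y,n)\in\Dc}\mu(B_n(y))\leq C_D\delta+o(1),\]
such that the following holds. Let $x_0,\dots,x_l$ be a backward path with $(D+1)N\leq l\leq(D+3)N$. Suppose that $x_l\notin B_n(y,2\varrho)$ for every $(y,n)\in\Dc$ with $n<l$. Let $(F_i)$ be the orbit of $m$-planes along this path determined by
\[F_{l-DN}=V(x_{l-DN}).\]
Then $F_i$ lies in the $\e'$-cone for all $0\leq i\leq l-N$.
\end{prop}

\begin{proof}
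Put $Q=(D+3)N$ and $\Lambda=e^{2bQ}$. Products of at most $Q$ matrices of the cocycle, and their inverses, are $\Lambda$-Lipschitz on the Grassmannian. Let $R=4b(D+3)+1$, so that $\Lambda^2e^{-RN}=e^{-N}$. Fix $r$ as in Lemma \ref{lem:LY} for this $R$, and put $L=\lceil4RN/|\chi|\rceil$.

Take $U$ from Lemma \ref{lem:traps} with $H=Q+2L$. The fields $U^{(i)}$ with $i\leq Q+L$ are both $(C_D\delta,L)$-slow and $(C_D\delta,L_0)$-slow. Let $V$ be the smooth field of Proposition \ref{prop:smooth}. By that proposition and Lemma \ref{lem:unique}, each $U^{(i)}$ is within $2e^{-RN}$ of $V$ outside a set of measure $C_D\delta+o(1)$.

Let $Z$ be the set of $y$ at which at least one of the inequalities
\[|U^{(Q)}(y)-V(y)|\leq2e^{-RN},\qquad|U^{(Q-DN)}(f^{DN}y)-V(f^{DN}y)|\leq2e^{-RN}\]
fails. Then $\mu(Z)\leq C_D\delta+o(1)$. By \eqref{eq:close}, for $0\leq n\leq Q$ there is a set $Z_n$ of measure at most $C_D\delta+o(1)$ outside which $|U^{(Q-n)}-U_\infty|=o(1)$, uniformly in $n$.

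Let $h$ be an upper bound for $\|V\|_r+\|U_\infty\|_r$ which is independent of $k$ and $\delta$. Take $t$ from Lemma \ref{lem:LY}(b) for the bound $2h+1$. By (P3) we can choose $\eta$ and $\delta_D$, depending only on $D$, so that whenever $(y,n)$ is not heavy for $Z$ and $\eta$, the set
\[Y_n=\{x\in B(f^ny,\varrho):gx\notin Z,\ x\notin Z_n\}\]
is $t$-dense in its ball. Here $g$ is the inverse branch taking $f^ny$ to $y$. Let $\Dc$ be given by Lemma \ref{lem:cover}.

Now consider a path as in the statement, and let $y=x_l$. No pair $(y,n)$ with $n<l$ is heavy. On $B(f^ny,\varrho)$ define
\[V_n=\Gamma^n\big(V|_{B(y,\varrho)}\big)\quad(n\geq0),\qquad V'_n=\Gamma^{n-DN}\big(V|_{B(f^{DN}y,\varrho)}\big)\quad(n\geq DN).\]
On $Y_n$ both fields are within $2\Lambda e^{-RN}$ of $U^{(Q-n)}$. They are therefore within $o(1)$ of $U_\infty$ and within $4\Lambda e^{-RN}$ of each other there.

Since $U_\infty$ is smooth and invariant in the limit, $\|\Gamma U_\infty-U_\infty\|_r=o(1)$. Lemma \ref{lem:LY}(b) thus gives
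\[\|V_{n+1}-U_\infty\|_r\leq e^{-R}\|V_n-U_\infty\|_r+o(1)\]
as long as $n<l$ and $\|V_n\|_r\leq2h+1$. By induction the norms do remain below $2h+1$, and
\begin{equation}\label{eq:near}
\|V_n-U_\infty\|_r\leq he^{-Rn}+o(1)\qquad(0\leq n\leq l).
\end{equation}
The same argument gives $\|V_n'\|_r\leq2h+1$ for $DN\leq n\leq l$.

We may therefore apply Lemma \ref{lem:LY}(b) to the two fields together:
\[\|V_{n+1}-V'_{n+1}\|_r\leq e^{-R}\|V_n-V'_n\|_r+C_D\Lambda e^{-RN}\qquad(DN\leq n<l).\]
After $N$ steps this yields $\|V_n-V_n'\|_r\leq C_D\Lambda e^{-RN}$ at $n=(D+1)N$.

The planes $V_{l-i}(x_i)$ form an orbit along the path, and $F_i=V'_{l-i}(x_i)$ for $i\leq l-DN$. These two orbits are within $C_D\Lambda e^{-RN}$ of each other at time $l-(D+1)N$. Hence they are within $C_D\Lambda^2e^{-RN}=o(1)$ at all times. By \eqref{eq:near}, $F_i$ is within $o(1)$ of $U_\infty(x_i)\subset W(x_i)$ for $i\leq l-N$.
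\end{proof}

\subsection{Completion of the induction}\label{ss:end}

Fix $D$, $\delta$ and the objects of Proposition \ref{prop:cut}. Call a vector \emph{good} if $\angle v>2\e'$. We are free to replace $\e'$ by any larger sequence tending to zero.

Start the chain at an arbitrary point with a good unit vector $v$, and fix $j\in[N,3N]$. Define the \emph{cut} $z=z_j$ to be the largest $i\in[1,j+DN]$ such that
\[x_{j+DN}\in B_n(y,2\varrho)\quad\text{for some }(y,n)\in\Dc\text{ with }n=j+DN-i,\]
and put $z=0$ if there is no such $i$. The cut depends on the far end of the path. By \eqref{eq:bowen} and the Markov property, if $i\geq1$ and $\mathcal E$ is an event determined by $x_0,\dots,x_i$, then
\begin{equation}\label{eq:indep}
\Pb_x(\mathcal E,\ z_j=i)\leq C\,\Pb_x(\mathcal E)\sum_{(y,n)\in\Dc,\ n=j+DN-i}\mu(B_n(y)).
\end{equation}

Suppose that $z\leq j-N$ and that $v_z$ is good. Proposition \ref{prop:cut} applies to $x_z,\dots,x_{j+DN}$. It shows that the orbit of $V(x_j)$ lies in the $\e'$-cone from time $z$ to time $j+(D-1)N$. By \eqref{eq:angle},
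\[\dist(v_j,V(x_j))\geq e^{-bj}\e'|v_z|.\]
Both $v_j$ and $V(x_j)$ are determined by the path up to the fixed time $j$, so Lemma \ref{lem:quotient} applies from that time. Outside an event of probability $o(1)$, we conclude that
\begin{equation}\label{eq:recover}
z\leq j-N\text{ and $v_z$ is good}\quad\Longrightarrow\quad|v_{j+(D-1)N}|\geq e^{-bj-o(N)}|v_z|.
\end{equation}
In particular, take $j=N$. By \eqref{eq:indep} we have $\Pb_x(z>0)\leq C_D\delta+o(1)$, so after enlarging $C_D$,
\begin{equation}\label{eq:first}
\E_x\log|v_{DN}|\geq-(b+C_D\delta)N-o(N).
\end{equation}

We use these estimates with two values of $D$. Fix $D_0\geq2$ with $(D_0-1)|\chi|>6b$. Given $\eta\in(0,1)$, choose $D_1\geq2b(D_0+4)/\eta$. Let $\delta$ be small depending on $\eta$, and set $N=\lfloor\delta T\rfloor$. We apply Proposition \ref{prop:cut} with parameters $(D_0,\delta)$ and $(D_1,(D_0+4)\delta/D_1)$, using a common $\e'$. For the rest of the proof the constants $C$ do not depend on $\eta$ or $\delta$.

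\begin{lem}\label{lem:cycle}
Start from any point with a good unit vector $v$. Let $\tau$ be the first time $i\geq N$ at which $v_i$ is good, or $(D_0+3)N$ if that is smaller. Then
\[\E_x\log|v_\tau|\geq-C\eta N-o(N),\qquad\Pb_x(v_\tau\text{ is not good})\leq C\eta\delta+o(1).\]
\end{lem}

\begin{proof}
With the second set of parameters, \eqref{eq:first} gives
\[\E_x\log|v_{N'}|\geq-\eta N-o(N)\]
at a time $N'=(D_0+4+o(1))N$, provided that $\delta$ is small. By Lemma \ref{lem:upper}, it follows that $\E_x\log|v_N|\geq-\eta N-o(N)$ and that
\begin{equation}\label{eq:badtimes}
\sum_{i\leq(D_0+3)N}\Pb_x(v_i\text{ is not good})\leq C\eta N+o(N).
\end{equation}
Hence $\E_x(\tau-N)\leq C\eta N+o(N)$, which proves the first assertion.

For the second assertion we use the parameters $(D_0,\delta)$. Sum \eqref{eq:indep} over $i$ and over $j\in(2N,3N]$, with $\mathcal E$ the event that $v_i$ is not good. For given $i$, each pair in $\Dc$ occurs for at most one $j$. By \eqref{eq:badtimes},
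\[\sum_{2N<j\leq3N}\Pb_x(v_{z_j}\text{ is not good})\leq(C\delta+o(1))(C\eta N+o(N)).\]
So we may fix $j\in(2N,3N]$ for which $v_z$ is good with probability at least $1-C\eta\delta-o(1)$.

Suppose that $v_z$ is good. If $z\geq N$, then $v_\tau$ is good, because $z\leq(D_0+3)N$. If $z<N$, then outside an event of probability $o(1)$ the implication \eqref{eq:recover} gives
\[|v_{j+(D_0-1)N}|\geq e^{-3bN-o(N)}|v_z|\geq e^{-6bN-o(N)}|v_j|.\]
Apply Lemma \ref{lem:upper} from time $j$, and recall that $(D_0-1)|\chi|>6b$. Outside a further event of probability $o(1)$, there is a good time in $[j,j+(D_0-1)N)$. So again $v_\tau$ is good.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:induction}]
Fix $K$, and let $v$ be a unit vector with $\angle v\geq\e$. By full growth of $t_k$ and Lemma \ref{lem:upper}, with probability $1-o(1)$ the vector becomes good before time $t_k=o(T)$.

From the first good time, apply Lemma \ref{lem:cycle} repeatedly, using the strong Markov property. Stop when time $KT$ has been reached, or when a repetition ends at a vector which is not good. Each repetition lasts between $N$ and $(D_0+3)N$ steps, so there are at most $2K/\delta$ of them.

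The expected logarithm of the norm at the final time is therefore at least $-CK\eta T-o(T)$. With probability at least $1-CK\eta-o(1)$, the final time is within $(D_0+3)N$ of $KT$. On the remaining event it is within $CKT$ of $KT$. Since one step changes $\log|v_i|$ by at most $b$,
\[\E_x\log|v_{KT}|\geq-CK^2(\eta+\delta)T-o(T).\]
Letting $k\to\infty$, then $\delta\to0$, and finally $\eta\to0$ shows that $T$ has full growth.
\end{proof}

After $d$ applications of Proposition \ref{prop:induction}, the sequence $T_0=S$ has full growth along a subsequence. The argument applies to any subsequence of the original systems. This proves \eqref{eq:goal}, and with it Theorems \ref{thm:random} and \ref{thm:main}.

\section{Exponents of expanding maps}\label{sec:derivative}

\begin{proof}[Proof of Corollary \ref{cor:derivative}]
The absolutely continuous invariant measure of $f$ is the equilibrium state of $-\log|\det Df|$, and this potential depends continuously on $f$. If $M$ is parallelizable, the result is therefore immediate from Theorem \ref{thm:main}.

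In general, embed $TM$ in $M\times\R^d$ with $d>2\dim M+1$, and let $E$ be its orthogonal complement. Since $Df$ identifies $TM$ with $f^*TM$, the bundles $E$ and $f^*E$ are stably isomorphic. Their rank exceeds $\dim M$, so they are isomorphic. Fix smooth isomorphisms $J_x\colon E_x\to E_{fx}$ of norm at most $\frac12$.

For $f'$ near $f$, let $J'_x$ be $J_x$ followed by orthogonal projection onto $E_{f'x}$. Then $Df'\oplus J'$ is a smooth $GL_d(\R)$-valued cocycle over $f'$ which depends continuously on $f'$. Its largest $\dim M$ exponents are those of $f'$, and Theorem \ref{thm:main} applies.
\end{proof}

\end{document}
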